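\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}
\newcommand{\tH}{\widetilde H}\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\td}{\operatorname{td}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\Def}{\operatorname{Def}}
\begin{document}

\title[T-duality for K\"ahler manifolds of $\Kn$ type]{T-duality for K\"ahler
manifolds of $\Kn$ type with arbitrary gerbes via Fourier--Mukai transform}
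\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fourier--Mukai transform, hyperk\"ahler manifolds, gerbes, mirror
symmetry}

\begin{abstract}
We determine which isometries of extended Mukai lattices are induced by
Fourier--Mukai equivalences between twisted hyperk\"ahler manifolds of $\Kn$
type. The manifolds need not be projective, and the gerbes may have infinite
order. It follows that every Lagrangian fibration of this type, with any
singular fibres and any gerbe, has a fibrewise Fourier--Mukai dual, and that
the infinitesimal mirror map of a transform integrates to an equivalence over
a whole period domain.
\end{abstract}
\maketitle

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, the mirror of a
Calabi--Yau manifold fibred in tori is obtained by dualizing the fibres. For an
algebraic elliptic K3 surface with a section, Bartocci, Bruzzo, Hern\'andez
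Ruip\'erez and Mu\~noz Porras \cite{BBHM} realized this duality as a
Fourier--Mukai transform. Their main theorem says that the transform is
invertible. On cohomology it exchanges the class of a point with the class of a
fibre, and it gives an isometry between two spaces of first order deformations.

The natural setting for such a duality is not algebraic. An isometry of the
Mukai lattice matches two families of K3 surfaces with B-fields. Their general
members are not projective, and for fibrewise duality they carry gerbes of
infinite order. We show that the duality holds throughout these families, for
all the isometries that can occur, and in every dimension.

For a hyperk\"ahler manifold $X$ and $b\in H^{0,2}(X)$, let $D(X,b)$ be the
derived category twisted by the gerbe $\exp(2\pi i b)$. If $X$ is of $\Kn$
type, every gerbe has this form, and $X$ has an extended Mukai lattice
$\Lambda_X$ with a Hodge structure depending on $b$. An isometry of such
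lattices is \emph{admissible} if it respects the orientations of the positive
directions and agrees up to sign with parallel transport on the discriminant
groups. Precise definitions are given in Section 2.

\begin{thm}\label{main}
Let $X$ be a K\"ahler manifold of $\Kn$ type, $n\ge1$, and let $Y$ be a
hyperk\"ahler manifold of dimension $2n$. Let $b\in H^{0,2}(X)$ and
$b'\in H^{0,2}(Y)$ be arbitrary.
\begin{enumerate}
\item If $\Phi\colon D(X,b)\to D(Y,b')$ is a Fourier--Mukai equivalence, then
$Y$ is of $\Kn$ type and $\Phi$ induces an admissible Hodge isometry
$\Lambda_X\to\Lambda_Y$.
\item If $Y$ is of $\Kn$ type, every admissible Hodge isometry
$\Lambda_X\to\Lambda_Y$ is induced by a Fourier--Mukai equivalence
$D(X,b)\to D(Y,b')$.
\end{enumerate}
\end{thm}

The duality of \cite{BBHM} corresponds to one isometry in the case $n=1$,
$b=b'=0$. Its fibrewise form extends to all Lagrangian fibrations of $\Kn$ type
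and all gerbes (Corollary \ref{fibrewise}).

Earlier work goes in two directions. Fibrewise duality was extended to
threefolds in \cite{BM}, and to compactified Jacobians of integral planar
curves in \cite{Ar}, with applications to hyperk\"ahler manifolds in
\cite{ADM,Bo,HaS}. Donagi and Pantev \cite{DP} allowed non-algebraic elliptic
surfaces with nodal fibres and gerbes of infinite order; see also \cite{BB}.
In the other direction, Theorem \ref{main} is known for projective K3 surfaces
with torsion gerbes \cite{Or,HS2,HMS,Re}. For projective untwisted manifolds of
higher dimension, the isometry and the lattice were found by Taelman \cite{Ta}
and Beckmann \cite{Be}. Many equivalences between projective manifolds were
obtained in \cite{KK,MSYZ,Zh} from the hyperholomorphic bundles of Buskin and
Markman \cite{Bu,Ma4}. The emphasis here is on reaching all dimensions with no
hypothesis of projectivity or torsion.

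We first treat manifolds of maximal Picard number with torsion gerbes, using
Markman's bundles and the wall-crossing argument of \cite{MSYZ}. A dimension
count shows that invertible kernels deform analytically; for infinitesimal
results see \cite{To,Ku}. Verbitsky's ergodic method \cite{Ve2} then spreads
the equivalences over the period domain. It misses some gerbes of infinite
order, and we reach these by twisting and regluing kernels. For part (1) we
deform until there are very few sheaves, an idea which comes from \cite{HMS}.

Section 2 sets up the notation and Section 3 deals with deformations of
kernels. Part (2) of the theorem is proved for rational periods in Section 4,
part (1) in Section 5, and part (2) in general in Section 6. Section 7 returns
to mirror symmetry. A congruence used in Section 5 is proved in the Appendix.

\section{Twisted complexes and periods}

A hyperk\"ahler manifold is a compact simply connected K\"ahler manifold whose
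holomorphic 2-forms are the multiples of a symplectic form $\sigma$. All those
we consider have dimension $2n$. ``Very general'' means outside a meagre set.

\smallskip
\emph{Twisted complexes.} A $\bar\partial$-closed $(0,2)$-form $b$ on a complex
manifold $Z$ defines an $\cO^*$-gerbe together with a smooth trivialization.
We write $D(Z,b)$ for the derived category of twisted $\cO_Z$-modules with
bounded coherent cohomology. If $Z$ is compact, its objects are described by
finite graded smooth vector bundles $E$ with a $\bar\partial$-superconnection
$A$ such that $A^2=-2\pi i b$ \cite[Thm.~4.2.1]{Bl}. For a $(0,1)$-form $a$,
the operator $\bar\partial-2\pi ia$ on the trivial bundle defines a
$\bar\partial a$-twisted line bundle $\cL(a)$. Hence only the class of $b$
matters. Manifolds of $\Kn$ type have torsion-free cohomology concentrated in
even degrees \cite{Ma2}, so all their gerbes arise in this way.

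For $F\in D(Z,b)$ put $\ch F=\sum(-1)^i\ch E^i\in H^\bullet(Z,\Q)$. This is the
Chern character of the untwisted perfect complex $F\otimes\mathcal C^\infty_Z$,
as in \cite{HS1}. It is multiplicative and commutes with pullbacks. It
satisfies Riemann--Roch for projections, by the index theorem for families. For
a sheaf, its leading term is the class of the support cycle.

Let $Z$ be compact K\"ahler, and let $W$ act on $H^{p,q}$ as $p-q$. Put
$W_b=e^{b+\bar b}We^{-b-\bar b}=W+2(b-\bar b)\cup$. Then
\begin{equation}\label{weil}
W_b\ch F=0\qquad\text{for all }F\in D(Z,b).
\end{equation}
To see this, take $b$ harmonic and choose a $(1,0)$-connection $\nabla$
preserving the grading of $E$. Give weight $k+q-p$ to a $(p,q)$-form with
values in endomorphisms of degree $k$. Then $(A+\nabla)^2+2\pi ib$ has weights
$0$ and $-2$. The Chern--Weil formula for superconnections gives
$e^{-b}\ch F\in\bigoplus_{p\ge q}H^{p,q}$. The same holds for
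$e^{-b-\bar b}\ch F$, which is real and so lies in $\bigoplus H^{p,p}$.

\smallskip
\emph{The Fourier--Mukai functors.} A \emph{kernel} between twisted
hyperk\"ahler manifolds $(X,b)$ and $(Y,b')$ is an object
$K\in D(X\times Y,b'-b)$. Its derived restrictions to the fibres are denoted by
$K_x$ and $K_y$. The associated functor $\Phi$ is a \emph{Fourier--Mukai
equivalence}, or simply an equivalence, if $K$ is invertible under convolution.
By Serre duality the inverse is then $K^\vee[2n]$. For projective manifolds and
torsion gerbes every exact equivalence is of this kind \cite{Or,CS}.

The class $\ch K\sqrt{\td(X\times Y)}$ defines a map $\Phi^H$ on rational
cohomology, compatible with composition. By \eqref{weil},
\begin{equation}\label{inter}
\Phi^HW_b=W_{b'}\Phi^H.
\end{equation}
We use two standard facts whose proofs are local \cite[4.5, 5.23]{Hu}. A simple
object with finite support and no negative self-extensions is a shift of a
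skyscraper $\cO_x$. A kernel taking skyscrapers to skyscrapers is a twisted
line bundle on the graph of a holomorphic map.

\smallskip
\emph{The extended Mukai lattice.} Let
$\tH(X)=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta$ be the orthogonal sum of the
Beauville--Bogomolov form and a plane with $\alpha^2=\beta^2=0$,
$(\alpha,\beta)=-1$. Identify $\wedge^2\tH(X)$ with $\mathfrak{so}(\tH(X))$ by
$(x\wedge y)z=(x,z)y-(y,z)x$. The \emph{period} of $(X,b)$ is the line spanned
by $\varphi=\sigma+(b,\sigma)\beta$. A \emph{Hodge} isometry is one that
matches the periods.

By \cite{LL,Ve1}, $\wedge^2\tH(X)$ acts faithfully on $H^\bullet(X,\Q)$,
compatibly with parallel transport. For $\lambda\in H^2$, the element
$\lambda\wedge\beta$ acts as cup product with $\lambda$, and we write
$e^\lambda$ for its exponential. Up to nonzero factors, $\alpha\wedge\beta$
acts on $H^k$ as $k-2n$, and $\bar\varphi\wedge\varphi$ acts as $W_b$. The
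annihilator of the class of a point is $\wedge^2\beta^\perp$.

We say that $\Phi$ \emph{induces} an isometry $g\colon\tH(X)\to\tH(Y)$ if
\[
\Phi^H\circ(x\wedge y)=(gx\wedge gy)\circ\Phi^H\qquad\text{for all }x,y.
\]
This determines $g$ up to sign, and $g$ is a Hodge isometry by \eqref{inter}.
For $n=1$ it means $\Phi^H=\pm g$.

For $X$ of $\Kn$ type, Beckmann's lattice \cite{Be} is
\[
\Lambda_X=e^{\delta/2}\bigl(\Z\alpha\oplus H^2(X,\Z)\oplus\Z\beta\bigr).
\]
Here $\delta=0$ if $n=1$. Otherwise $\delta$ is a class of square $2-2n$ and
divisibility $2n-2$, and all such classes are congruent modulo 2. (The
divisibility of a vector $x$ in a lattice $L$ is the positive generator of
$(x,L)$.) Let $\Gamma_X$ be the group of isometries of $\Lambda_X$ which
preserve the orientation of the positive 4-spaces and act as $\pm1$ on the
discriminant group. An isometry $\Lambda_X\to\Lambda_Y$ is \emph{admissible}
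if it is an element of $\Gamma_X$ followed by a parallel transport. The
stabilizer of $\beta$ in $\Gamma_X$ is generated by the monodromy group and the
$e^\lambda$ with $\lambda$ integral \cite[\S9]{Ma1}.

\smallskip
\emph{Marked manifolds.} Fix one of these lattices $\Lambda$, with its group
$\Gamma$, and let $m=\operatorname{rk}\Lambda-2$, which is $22$ or $23$. A
\emph{cusp} is an isotropic vector of divisibility one in $\Lambda$. Eichler's
criterion \cite[Prop.~3.3]{GHS} applies to an even lattice containing two
orthogonal hyperbolic planes. It says that two primitive vectors with the same
square, and with the same class $x/\operatorname{div}x$ in the discriminant
group, are related by an oriented isometry acting trivially on that group. So
$\Gamma$ is transitive on cusps. Let
\[
\cP=\{[\varphi]\in\PP(\Lambda_\C):\varphi^2=0,\ (\varphi,\bar\varphi)>0\}.
\]
Write $\cP_v$ and $\cP_{v,w}$ for the subsets orthogonal to $v$, and to two
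independent rational vectors $v,w$. They are smooth, of dimensions $m-1$ and
$m-2$. A period is \emph{rational} if the plane spanned by
$\operatorname{Re}\varphi$ and $\operatorname{Im}\varphi$ is defined over $\Q$.
Rational periods are dense in $\cP_{v,w}$.

A \emph{marked manifold} is a triple $\bX=(X,b,\eta)$ with
$\eta\colon\Lambda_X\to\Lambda$ admissible. It has a cusp $v=\eta(\beta)$ and a
period $\varphi\in\cP_v$. We write $\bX\sim\bY$ if some equivalence induces
$\eta_Y^{-1}\eta_X$. The sign of a marking is irrelevant to this relation.
Part (2) of Theorem \ref{main} says that \emph{marked manifolds with the same
period are equivalent}.

For any twisted hyperk\"ahler manifold let $\Def(X,b)$ be the germ of
$\Def(X)\times\C$. The twist at $(t,s)$ is the $(0,2)$-part on $X_t$ of the
closed form $b+s\bar\sigma$, with $b$ harmonic. For a marked manifold the local
Torelli theorem identifies this germ with that of $\cP_v$. We denote by
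$\bX_\psi$ the deformation with period $\psi$.

We use the global Torelli theorem in the following form; see
\cite[\S\S2, 5]{Ma1} and \cite{AV,BHT}. For a cusp $v$, the lattice
$L_v=v^\perp/\Z v$ contains a set of primitive \emph{wall classes}. This set
depends $\Gamma$-equivariantly on $v$, and its elements have negative and
bounded squares. A period $\varphi\in\cP_v$ puts a Hodge structure on $L_v$,
and the orientation selects a component $\cC$ of the cone of positive real
$(1,1)$-classes. The hyperplanes orthogonal to wall classes of type $(1,1)$ cut
$\cC$ into \emph{chambers}. These are exactly the K\"ahler cones of the marked
manifolds with cusp $v$ and period $\varphi$. The chamber determines the marked
manifold up to isomorphism and the substitutions
$(b,\eta)\mapsto(b+\lambda^{0,2},\eta e^{-\lambda})$, with $\lambda$ integral.
Such a substitution is realized by a twisted line bundle, so the chamber
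determines the class for $\sim$.

Since the squares are bounded, only finitely many wall classes are orthogonal
to members of a compact set of positive 3-spaces. We call this \emph{local
finiteness}.

\section{Inversion and deformation of kernels}

\begin{lemma}\label{crit}
Let $K$ be a kernel whose Chern character is a parallel transport of that of an
invertible kernel. Suppose that, for every $x\in X$, the groups
$\Ext^i(K_{x'},K_x)$ vanish for $i\notin[0,2n]$, and vanish in all degrees for
all but finitely many $x'$. Suppose the same for the $K_y$. Then $K$ is
invertible.
\end{lemma}

\begin{proof}
Let $Q$ be the convolution of $K$ and $K^\vee[2n]$ on $X\times X$. The derived
fibre of $Q_x$ at $x'$ is $\operatorname{RHom}(K_{x'},K_x)[2n]$. So $Q_x$ is
locally a complex of free modules in degrees $[-2n,0]$ with cohomology of
finite length. By the acyclicity lemma it is a sheaf. By Riemann--Roch
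$\ch Q=\ch\cO_\Delta$, so $Q_x$ has length one. Thus $Q$ is a twisted line
bundle on the graph of a map $h$, and this graph is homologous to the diagonal.
The map $h$ has degree one and preserves a K\"ahler class, hence is an
automorphism. Therefore $Q$ is invertible. The same holds on $Y\times Y$.
\end{proof}

\begin{prop}\label{kur}
Let $K$ be an invertible kernel between twisted hyperk\"ahler manifolds. There
is an analytic germ $S\subset\Def(X,b)\times\Def(Y,b')$, of dimension at least
$\max(b_2(X),b_2(Y))-2$, with the following properties.
\begin{enumerate}
\item An Artinian subscheme through the origin lies in $S$ if and only if $K$
extends over it as a twisted perfect complex.
\item Every point of $S$ carries an invertible kernel with Chern character
$\ch K$.
\item The projection $S\to\Def(X,b)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Convolution with $K$ identifies $\Ext^i(K,K)$ with
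$\Ext^i(\cO_\Delta,\cO_\Delta)$, on either $X\times X$ or $Y\times Y$. The
spectral sequence starting from $H^p(\wedge^qT)$ gives
\[
\Ext^1(K,K)=0,\qquad\dim\Ext^2(K,K)\le\min(b_2(X),b_2(Y)).
\]
We apply Kuranishi's construction; for a fixed manifold compare \cite{We}.
Represent $K$ by $(E,A)$. The algebra $\mathfrak e$ of $(0,\bullet)$-forms with
values in $\operatorname{End}E$, with $d=[A,\cdot\,]$, is an elliptic complex
computing $\Ext^\bullet(K,K)$. The nearby complex structures on $X\times Y$ are
given by Beltrami differentials $\mu_t$, holomorphic in $t$. Projection onto
$T^{0,1}$ identifies their algebras of $(0,\bullet)$-forms with the original
one. The twists $b'_t-b_t$ then depend holomorphically on $t$, and
$A_t=A+\mu_t\lrcorner\nabla$ is a $\bar\partial_t$-superconnection. For
$\varepsilon\in\mathfrak e^1$ put
\[
R(t,\varepsilon)=(A_t+\varepsilon)^2+2\pi i(b'_t-b_t)\in\mathfrak e^2.
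\]
Since $H^1(\mathfrak e)=0$, the implicit function theorem in Sobolev spaces
gives a unique small solution $\varepsilon(t)$ of $d^*\varepsilon=0$,
$d^*R=0$. It is holomorphic in $t$, and smooth by elliptic regularity.

Let $S$ be the zero scheme of the harmonic part of $R(t,\varepsilon(t))$. As
usual, the identity $[A_t+\varepsilon,R]=0$ implies $R=0$ on $S$, and any
solution over an Artinian base can be put in the gauge $d^*\varepsilon=0$. This
gives (1). The germ $S$ is cut out by $\dim\Ext^2(K,K)$ equations in a manifold
of dimension $b_2(X)+b_2(Y)-2$, which gives the bound.

For $t\in S$, the groups $\Ext^i(K_{t,x'},K_{t,x})$ are computed by elliptic
complexes depending continuously on $(t,x,x')$. For small $t$, semicontinuity
shows that they vanish unless $0\le i\le2n$ and $x'$ lies in a small ball about
$x$. The set of $x'$ where they do not vanish is compact and analytic, hence
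finite. The same holds on $Y$, and Lemma \ref{crit} gives (2). Finally,
\eqref{inter} shows that the period of $(X_t,b_t)$ determines that of
$(Y_t,b'_t)$, which gives (3).
\end{proof}

By (3), the image of $S$ in $\Def(X,b)$ is an analytic germ. We say that $\Phi$
\emph{deforms along} a smooth germ $T$ if $T$ lies in this image. Then $T$
lifts holomorphically to $S$. Convolution commutes with base change, so (1)
shows that a composition deforms along $T$ whenever its factors deform along
$T$ and its image.

\begin{corol}\label{open}
Let $\Phi$ realize $\bX\sim\bY$, with cusps $v\ne\pm w$ and period $\varphi$.
Then $\Phi$ deforms along $\cP_{v,w}$, and $\bX_\psi\sim\bY_\psi$ for all
$\psi\in\cP_{v,w}$ near $\varphi$.
\end{corol}

\begin{proof}
By \eqref{inter} the two periods agree on $S$. So $S$ injects into the smooth
germ $\cP_{v,w}$ of dimension $m-2$, and $\dim S\ge m-2$.
\end{proof}

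\emph{Sheaves on very general deformations.}

\begin{lemma}\label{general}
Let $T\subset\Def(X,b)$ be an irreducible germ, and let $V$ be the linear span
of its periods. At a very general point of $T$, the Chern character of every
twisted complex is annihilated by $\bar V\wedge V$.
\end{lemma}

\begin{proof}
For a rational class $c$, the real analytic equation
$(\bar\varphi_t\wedge\varphi_t)c=0$ holds either on a nowhere dense set or on
all of $T$. In the second case, separating holomorphic and antiholomorphic
variables gives $(\bar\varphi_{t'}\wedge\varphi_t)c=0$ for all $t,t'$. There
are countably many $c$, so \eqref{weil} concludes the proof.
\end{proof}

\begin{lemma}\label{vertical}
Let $\bX$ have cusp $v$ and period $\varphi$. Let $w\in\Lambda$ be isotropic,
orthogonal to $v$ and $\varphi$, and not a multiple of $v$. Let $f$ be a
primitive class proportional to its image in $L_v$. For very general
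$\psi\in\varphi+\C v+\C w$ near $\varphi$:
\begin{enumerate}
\item there is a Lagrangian fibration $p\colon X_\psi\to\PP^n$ with
$c_1(p^*\cO(1))=\pm f$;
\item every nef line bundle on $X_\psi$ has class in $\Z f$;
\item every twisted sheaf on $\bX_\psi$ is supported on finitely many fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
For very general $\psi$ the N\'eron--Severi group is orthogonal to $f$. This
gives (2). It also shows that all walls contain $f$, so one of $\pm f$ is nef.
On a manifold of $\Kn$ type a primitive nef isotropic class defines a
Lagrangian fibration over $\PP^n$ (\cite[Thm.~1.3]{Ma3} and \cite{Mat}), which
gives (1). By Lemma \ref{general}, Chern characters are annihilated by
$w\wedge v$, that is, by $f$. Each irreducible component $Z$ of a support is
itself the support of a twisted sheaf. Hence $f\cdot[Z]=0$ and $p(Z)$ is a
point.
\end{proof}

\section{The case of rational periods}

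In this section $\varphi$ is rational and $N=\Lambda\cap\varphi^\perp$, a
lattice of signature $(2,m-2)$. Marked manifolds with period $\varphi$ are
projective and their gerbes are torsion.

An even indefinite lattice contains a hyperbolic plane if its rank exceeds the
number of generators of its discriminant group by at least three
\cite[Cor.~1.13.5]{Ni}. We apply this only to lattices of rank at least $19$
whose discriminant groups have at most five generators. If $u_1,u_2$ is the
standard basis of a hyperbolic plane in $N$, and $x\in N$ is orthogonal to it,
then
\begin{equation}\label{wx}
w(x)=x+u_1-\tfrac12x^2u_2
\end{equation}
is a cusp. In particular cusps are Zariski dense in the projective quadric
of $N$.

\begin{prop}\label{rational}
Marked manifolds with the same rational period are equivalent.
\end{prop}

For $n=1$ this is \cite[Thm.~0.1]{HS2}. Let $n\ge2$. Call two isotropic vectors
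$v,w$ a \emph{good pair} if $(v,w)\ge2$ and $x\mapsto((x,v),(x,w))$ maps
$\Lambda$ onto $\Z^2$. Over $\Q$, both $L_v$ and $L_w$ are then identified with
$\langle v,w\rangle^\perp$. This identification respects the cones $\cC$,
because the positive vector $v+w$ pairs with the same sign with $v$ and $w$.

\begin{lemma}\label{markman}
Let $\bX$ and $\bY$ have the same rational period. If their cusps form a good
pair and their K\"ahler cones meet, then $\bX\sim\bY$.
\end{lemma}

\begin{proof}
We first show that good pairs with given $r=(v,w)$ form one $\Gamma$-orbit.
Write $\Lambda=\langle u,v\rangle\oplus L$ with $u^2=0$, $(u,v)=1$, and
$w=ru+l+kv$. Then $l^2=-2rk$ and $r\Z+(l,L)=\Z$. By Eichler's criterion we may
suppose $l$ orthogonal to a hyperbolic plane $\langle u_1,u_2\rangle\subset L$.
Using the stabilizer of $v$ we may replace $l$ by $l+ra$ for any $a\in L$. This
replaces $k$ by $k-(l,a)-ra^2/2$. Take $a=a_0+u_1+ju_2$ with
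$a_0\perp u_1,u_2$. Then $l$ acquires divisibility one, and suitable $a_0$ and
$j$ give $k=-1$. Eichler's criterion now proves the claim.

Let $\Sigma$ be a K3 surface with Picard group $\Z h$, $h^2=2r$. Let $\Sigma'$
be the moduli space of stable bundles with Mukai vector $(r,h,1)$. Through the
McKay correspondence the universal bundle gives a vector bundle $\mathcal U$ on
$\Sigma'^{[n]}\times\Sigma^{[n]}$, which is an invertible kernel. We use two
results about it.

First, write the extended lattices as the sums of the Mukai lattices of the
surfaces with $\langle2-2n\rangle$. Then $\mathcal U$ induces the sum of
Mukai's isometry and the identity \cite[Thm.~7.4]{Be}. This is admissible, and
with a suitable choice of signs the two cusps form a good pair with product
$r$. So we may choose markings for which they are $v$ and $w$.

Second, the identification $L_v\otimes\Q\simeq L_w\otimes\Q$ is a Hodge
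isometry matching two K\"ahler classes. Consider the connected component,
containing these Hilbert schemes, of the space of marked pairs with that
property. Then $\PP(\mathcal U)$ deforms to a holomorphic projective bundle on
every pair in the component. For projective pairs, the corresponding twisted
bundle is an invertible kernel. This is \cite[Thm.~8.4]{Ma4} together with
\cite[Thm.~2.3]{KK}, as stated in \cite[\S1.4]{MSYZ}.

The pairs $(\psi,\kappa)$ with $\psi\in\cP_{v,w}$ and $\kappa\in\cC$ form a
connected manifold. The walls for $v$ and $w$ remove from it a locally finite
union of submanifolds of codimension three. Hence $(X,Y)$ lies in the component
above. The deformed projective bundle comes from a twisted holomorphic
structure on the smooth bundle $\mathcal U$, so the induced isometry is
unchanged. We obtain an equivalence between marked manifolds with the cusps and
the K\"ahler cones of $\bX$ and $\bY$. Their common period is orthogonal to $w$
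and agrees with $\varphi$ modulo $v$, so it is $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Consider first two adjacent chambers for one cusp $v$; here we follow
\cite{MSYZ}. Let $e\in N\cap v^\perp$ lift the wall class that separates them.
The orthogonal complement of $e$ in $(N\cap v^\perp)/\Z v$ contains a
hyperbolic plane, which we lift to $N$. In \eqref{wx} choose $x$ with
$(x,v)\ge2$ and $(x,e)/(x,v)=1/k$, for a large integer $k$. Then $v$ and
$w=w(x)$ form a good pair.

The sublattice $\langle e,v,w\rangle$ is primitive. So the line of $e$
corresponds in $L_w$ to the line of the primitive vector $ke-v$, whose square
is $k^2e^2$. For large $k$ this is not a wall class. A general point of the
common face therefore lies inside a chamber for $w$, and this chamber meets
both of the given ones. By Lemma \ref{markman} and local finiteness, all marked
manifolds with cusp $v$ and period $\varphi$ are equivalent.

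Now let $v,v'\in N$ be cusps with $(v,v')\ne0$. Choose a hyperbolic plane in
$N\cap\langle v,v'\rangle^\perp$, and choose $x$ with
$|(x,v)|,|(x,v')|\ge2$. Up to signs, $w(x)$ forms a good pair with both $v$ and
$v'$, and Lemma \ref{markman} applies. If $(v,v')=0$, pass through a cusp of
$N$ orthogonal to neither.
\end{proof}

For each cusp $u\in N$ choose a marked manifold $\bX_u$ with cusp $u$ and
period $\varphi$.

\begin{lemma}\label{factor}
Let $\Phi$ be an equivalence from $\bX_v$ to a twisted hyperk\"ahler manifold.
Suppose that for every cusp $u\ne\pm v$ in $N$ there is a $\Psi$ realizing
$\bX_u\sim\bX_v$ such that $\Phi\Psi$ deforms along $\cP_{u,v}$. Then $\Phi$
deforms along $\cP_v$.

In particular, if $\bX$ and $\bY$ have cusp $v$ and rational period $\varphi$,
then $\bX_\psi\sim\bY_\psi$ for all $\psi\in\cP_v$ near $\varphi$.
\end{lemma}

\begin{proof}
By Corollary \ref{open}, $\Psi^{-1}$ deforms along $\cP_{u,v}$, and hence so
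does $\Phi$. An analytic subgerm of $\cP_v$ containing infinitely many
hypersurfaces is the whole germ. For the last assertion the hypothesis holds by
Proposition \ref{rational} and Corollary \ref{open}.
\end{proof}

\section{Action on cohomology}

We now prove part (1) of Theorem \ref{main}. Call $\Phi$ \emph{standard} if
$\Phi^H$ is a parallel transport followed by $\pm e^\lambda$, with $\lambda$
integral. Part (1) is clear for standard equivalences.

The bracket $[z\wedge x,z\wedge y]$ equals $\pm z^2\,x\wedge y$ plus a
combination of $z\wedge x$ and $z\wedge y$. Hence, if two subspaces $V_1,V_2$
have a non-isotropic vector in common,
\begin{equation}\label{lie}
\wedge^2V_1\text{ and }\wedge^2V_2\text{ generate the Lie algebra }
\wedge^2(V_1+V_2).
\end{equation}

\begin{lemma}\label{dichotomy}
Let $\Phi$ be a non-standard equivalence from a marked manifold with cusp $v$
to a twisted hyperk\"ahler manifold $(Y,b')$. Then $b_2(Y)\le m$, and $\Phi$
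does not deform along $\cP_v$. Moreover $\Phi$ deforms along
$\cP\cap\PP(\Pi^\perp)$ for some rational plane $\Pi$ containing $v$.
\end{lemma}

\begin{proof}
Let $T$ be a component of maximal dimension of the image of $S$. Then
$\dim T\ge\max(m,b_2(Y))-2$, so the span $V$ of $T$ has codimension at most one
in $v^\perp_\C$. If $V$ is a rational hyperplane $\Pi^\perp$, then $T$ is the
whole germ of $\cP\cap\PP(\Pi^\perp)$. It has dimension $m-2$, and all the
assertions follow.

Suppose that $V$ is not a rational hyperplane. Then a subalgebra defined over
$\Q$ which contains $\bar V\wedge V$ contains $\wedge^2v^\perp$. Indeed, if
$V=v^\perp_\C$ or $V\ne\bar V$, we have $\bar V\wedge V=\wedge^2v^\perp_\C$. In
the remaining case apply \eqref{lie} to $V$ and a different conjugate of $V$
under $\operatorname{Aut}\C$.

Apply this to the annihilators of Chern characters. By Lemma \ref{general}, at
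a very general point of $T$ the Chern character of every twisted sheaf is
annihilated by a K\"ahler class. So every twisted sheaf has finite support. Up
to a shift, the inverse of the deformed equivalence then takes skyscrapers to
skyscrapers. Its kernel is a twisted line bundle on the graph of an injective
map $Y_t\to X_t$, which is an isomorphism. Thus $\Phi$ is standard, a
contradiction.
\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{main}]
Choose a marking of $(X,b)$. The assertion is unchanged by deformation of
$\Phi$, so by Lemma \ref{dichotomy} we may assume that the period $\varphi$ is
rational. For each cusp $u\in N$ let $\Psi_u$ realize $\bX_u\sim\bX$. It
suffices to show that some $\Phi\Psi_u$ is standard. Suppose that none is, and
let $\Pi_u\ni u$ be the planes given by Lemma \ref{dichotomy}.

Let $\mathfrak k\subset\wedge^2\Lambda_\C$ be the subalgebra of elements which
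$\Phi^H$ conjugates into $\wedge^2\beta_Y^\perp$. By \eqref{inter} it contains
$\bar\psi\wedge\psi$ for all periods $\psi\perp\Pi_u$ near $\varphi$. Hence it
contains $\wedge^2\Pi_u^\perp$. All the $\Pi_u^\perp$ contain
$\operatorname{Re}\varphi$, so \eqref{lie} gives
\[
\mathfrak k\supset\wedge^2\Bigl(\bigcap_u\Pi_u\Bigr)^\perp,
\qquad\text{whereas}\qquad
\dim\mathfrak k\le\binom{b_2(Y)+1}2\le\binom{m+1}2 .
\]
The $\Pi_u$ are not all equal, since the cusps span $N_\Q$. Therefore their
intersection is a line, spanned by a primitive vector $w\in N$, and
$\mathfrak k=\wedge^2w^\perp\simeq\wedge^2\beta_Y^\perp$. This algebra is not
semisimple, so $w^2=0$. Also $\Pi_u=\langle u,w\rangle$ for $u\ne\pm w$.

If $w$ is a cusp, then $\Phi\Psi_w$ deforms along $\cP_w$ by Lemma
\ref{factor}. This contradicts Lemma \ref{dichotomy}. So $w$ has divisibility
$d>1$, and $n\ge2$.

The lattice $(N\cap w^\perp)/\Z w$ contains a hyperbolic plane. Lift it to $N$
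and let $u$ be a cusp in it. In terms of $\bX_u$, the orthogonal complement of
this plane is $e^\mu H^2(X_u,\Z)$, with $\mu\in\delta/2+H^2(X_u,\Z)$. Thus
$w=f+(f,\mu)\beta$, where $f$ is primitive, isotropic and of divisibility $d$.
Since $d$ divides $n-1$ \cite[Lemma 2.5]{Ma3}, we have $(f,\mu)\in d\Z$. After
tensoring with a twisted line bundle we may therefore assume $w=f$.

Deform $\Phi\Psi_u$ to a very general point of $\varphi+\C u+\C w$, and call
the result again $\Phi\colon D(X,b)\to D(Y,b')$, with kernel $K$. By Lemma
\ref{vertical}, each indecomposable object $F_y=\Phi^{-1}(\cO_y)$ is supported
on one fibre of a Lagrangian fibration with fibre class $\pm f^n$. These
supports cover $X$, so we may choose $y$ for which the fibre is smooth.

The class $c=\ch F_y\sqrt{\td X}$ is mapped by $\Phi^H$ to the class of a
point. It is therefore annihilated by $\wedge^2f^\perp$, which contains
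$\alpha\wedge\beta$. So $c$ has pure degree $2n$, and $c=kf^n$ with $k\in\Z$.
Let $G$ be the direct image of $K$ in the topological K-theory of $X$. The
Chern classes of $X$ vanish on a smooth fibre, and hence
\[
1=\int_Y\Phi^H(c)\sqrt{\td Y}=\int_Xc\,\sqrt{\td X}\,\ch G=k\int_Xf^n\ch G .
\]
By Proposition \ref{congruence} the last integral is divisible by every prime
factor of $d$. This contradiction completes the proof.
\end{proof}

\section{The case of arbitrary periods}

\emph{Orbits of periods.} Let $M$ be a lattice of signature $(3,k)$, $k\ge3$,
and let $\Gamma_M\subset SO^0(M_\R)$ have finite index in $O(M)$. Periods in
$M_\C$ are defined as before. The closure of a $\Gamma_M$-orbit of periods is
of one of three kinds \cite{Ve2}, \cite[\S3]{BL}. It is the orbit of a rational
period, or the whole period domain, or the set of periods whose planes contain
a translate of a given rational vector. In every case \emph{it contains a
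rational period}. We need a version that keeps track of chambers.

\begin{lemma}\label{ergodic}
Let $\varphi$ be a period in $M_\C$, and let $\cC$ be a component of the
positive cone of $\varphi^\perp\subset M_\R$. Let $\cF\subset\cC$ be a cone
containing all the points of $\cC$ near some nonzero boundary point $z$. Then
there is a rational period $\varphi_0$ such that, for every $\kappa_0$ in the
corresponding cone of $\varphi_0^\perp$, the pair $(\varphi_0,\kappa_0)$ is a
limit of pairs $(\gamma\varphi,\gamma\kappa)$ with $\gamma\in\Gamma_M$ and
$\kappa\in\cF$.
\end{lemma}

\begin{proof}
Let $H\simeq SO^0(1,k)$ be the connected group fixing the plane of $\varphi$
pointwise. By Ratner's theorem \cite{Ra},
$\overline{\Gamma_MH}=\Gamma_MH'$ for a closed group $H'\supset H$ in which
$\Gamma_M\cap H'$ is a lattice. The stabilizer of the period is
$SO(2)\times H$, and $SO(2)$ is compact. So there is $g_0\in\Gamma_MH'$ such
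that $\varphi_0=g_0\varphi$ is rational.

Let $a\in H$ be a hyperbolic translation with attracting point $z$, and let $O$
be a neighbourhood of $1$ in $H$. Shah's theorem \cite{Sh} says that
$\bigcup_{j\ge j_0}\Gamma_MOa^j$ is dense in $\Gamma_MH'$ for every $j_0$; an
open piece of a horospherical subgroup already suffices in place of $O$. Fix
$\kappa_1\in\cC$. For small $O$ and large $j$ we have
$Oa^j\kappa_1\subset\cF$. Since $g_0H\subset\Gamma_MH'$, and $H$ is transitive
on the rays of $\cC$, the lemma follows.
\end{proof}

\emph{Change of gerbe and of chamber.}

\begin{lemma}\label{twist}
Suppose that, for all $s$ in a nonempty open subset of $\C$, there is an
equivalence $D(X,b+s\bar\sigma_X)\to D(Y,b'+s\bar\sigma_Y)$ inducing a given
isometry. Then there is one for every $s\in\C$.
\end{lemma}

\begin{proof}
Put $\xi=\bar\sigma_Y-\bar\sigma_X$. For a rational class $c$ on $X\times Y$,
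the equation $W_{b'-b+s\xi}\,c=0$ is real affine in $s$. If it holds on an open
set, then $\xi c=0$. Choose a very general $s$ in the given set, with kernel
$K$ and support $Z$. By \eqref{weil}, every component $Z_i$ of $Z$ satisfies
$\xi\cdot[Z_i]=0$. Integrating $\xi\wedge\bar\xi$ against a power of a K\"ahler
form shows that $\xi$ vanishes on the smooth locus of $Z_i$. By resolution of
singularities and generic smoothness, it vanishes on every stratum of $Z$.
Hence its integral over every subanalytic 2-chain in $Z$ is zero.

On a neighbourhood which retracts onto $Z$ we can therefore write $\xi=da$. By
Stokes' theorem $a$ defines a class in $H^1(Z,\C)$. After subtracting a closed
form we may assume that $a$ has integral zero over all loops in $Z$. For
$t\in\C$ put
\[
K'=K\otimes\cL(ta^{0,1})\in D(X\times Y,\,b'-b+(s+t)\xi).
\]
Then $\ch K'=\ch K$. For $x,x'\in X$, the restrictions $a_x$ and $a_{x'}$ have
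the same differential $\bar\sigma_Y$. Their difference is closed and has no
periods on the intersection $Z_x\cap Z_{x'}$ of the two slices of $Z$. So it is
exact near this set, and the two twisted line bundles are isomorphic there. It
follows that $\Ext^i(K'_{x'},K'_x)\simeq\Ext^i(K_{x'},K_x)$. The same holds for
points of $Y$, and Lemma \ref{crit} shows that $K'$ is invertible.
\end{proof}

\begin{prop}\label{samecusp}
Marked manifolds with the same cusp and the same period are equivalent.
\end{prop}

\begin{proof}
It suffices to treat $\bX^+$ and $\bX^-$ with adjacent K\"ahler cones,
separated by a wall class $e$. Identify $L_v$ with the complement of a
hyperbolic plane containing the cusp $v$, and write the period as $\sigma+sv$
with $\sigma\in L_v\otimes\C$. Varying $s$ changes only the gerbes. By Lemma
\ref{twist} it is enough to prove $\bX^+\sim\bX^-$ for all small $s$. If
$\sigma$ is rational, this is Lemma \ref{factor}.

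Suppose that $\sigma$ is not rational. Let $M=e^\perp\subset L_v$. Let
$\cC\subset M_\R$ be the positive cone, and let $\cF\subset\cC$ be the interior
of the common face. There is a real $(1,1)$-class $\tau\ne0$ orthogonal to all
rational $(1,1)$-classes. It lies in $M_\R$ and on every wall, so
$\cF=\cC\cap(\cF+\R\tau)$. Take $\kappa\in\cF$ not proportional to $\tau$. The
line $\kappa+\R\tau$ meets the boundary of $\cC$ at a point $z\ne0$, and
$\cF+\R\tau$ is a neighbourhood of $z$. Thus Lemma \ref{ergodic} applies, with
a group $\Gamma_M$ of elements of $\Gamma$ fixing $e$ and the hyperbolic plane.

Let $\sigma_0$ be the rational period so obtained. Choose $\kappa_0$ on no wall
for $\sigma_0$ other than $e^\perp$. For a small $\epsilon>0$, the classes
$\kappa_0\pm\epsilon e$ are K\"ahler on marked manifolds $\bX_0^\pm$ with
period $\sigma_0$. Let $(\gamma\sigma,\gamma\kappa)$ be close enough to
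$(\sigma_0,\kappa_0)$, with $\kappa\in\cF$. Then $\gamma\kappa\pm\epsilon e$
are K\"ahler on the deformations $(\bX^\pm_0)_{\gamma\sigma}$. By local
finiteness, $e^\perp$ is the only wall meeting the segment between these two
classes. So these deformations have the K\"ahler cones of $X^\pm$, remarked by
$\gamma$. By Lemma \ref{factor} they are equivalent at the periods
$\gamma\sigma+sv$, for all small $s$.
\end{proof}

\emph{Regluing a fibrewise transform.} The next lemma adapts the construction
of \cite{DP,BB} to kernels about which nothing is known except the support. The
use of one-parameter groups comes from \cite{Ro}.

\begin{lemma}\label{reglue}
Let $K$ realize $\bX\sim\bY$, with cusps $v,w$ and period $\varphi$. Suppose
that $X$ and $Y$ have Lagrangian fibrations $p,q$ over $\PP^n$ and that $K$ is
supported on $X\times_{\PP^n}Y$. Change the gerbe of $X$ so that the period
becomes $\varphi+sv$, for any $s\in\C$. The resulting marked manifold is
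equivalent to one with cusp $\pm w$, whose underlying manifold $Y^s$ is a
Shafarevich--Tate twist of $Y$. The kernel is again supported on the fibre
product.
\end{lemma}

\begin{proof}
Normalize $\sigma_X$ so that the new twist is $b+s\bar\sigma_X$. All components
of the fibres are Lagrangian. As in Lemma \ref{twist}, $\bar\sigma_X$ is
therefore exact near each fibre. Choose an open cover $\{B_i\}$ of $\PP^n$ with
$\bar\sigma_X=\bar\partial a_i$ over $B_i$. Over $B_i$, the complex
$K_i=K\otimes\cL(-sa_i)$ is an invertible kernel from $(X,b+s\bar\sigma_X)$ to
$(Y,b')$. All convolutions here have proper supports.

Over $B_i\cap B_j$, the kernel $G_{ij}(s)=K_i*K_j^{-1}$ is the conjugate by $K$
of tensor product with the line bundle $\cL(s(a_j-a_i))$. These kernels form a
holomorphic family in $s$, with
\[
G_{ij}(0)=\cO_\Delta,\qquad G_{ij}(s+s')\simeq G_{ij}(s)*G_{ij}(s').
\]
Fix a fibre of $q$. For small $s$, semicontinuity and compactness show that
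$G_{ij}(s)$ takes skyscrapers on this fibre to skyscrapers on the same fibre.
By the group law this holds for all $s$. So $G_{ij}(s)$ is a twisted line
bundle on the graph of an automorphism $\exp(s\xi_{ij})$, where $\xi_{ij}$ is a
vertical holomorphic vector field. The $\xi_{ij}$ form a cocycle.

Reglue $Y$ by these automorphisms to obtain $Y^s$. Such twists are the
degenerate twistor deformations of $Y$ \cite[Thm.~1.2]{AR}, and these are all
K\"ahler \cite{SV}. Thus $Y^s$ is of $\Kn$ type. Over small open sets
$O\subset Y^s$, once the gerbes are trivialized, the $K_i$ restrict to
isomorphic complexes on $X\times O$. Like $\cO_\Delta$, they have no negative
self-extensions, and their endomorphism ring is $\cO(O)$. Local isomorphisms
between them therefore define a class in $H^2(Y^s,\cO^*)$. By
\cite[3.2.4]{BBD} they glue to a kernel $K^s$ twisted by this class. Its
convolutions with $(K^s)^\vee[2n]$ fix every skyscraper, since this can be
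checked over the $B_i$. So $K^s$ is invertible.

By part (1) of Theorem \ref{main}, $K^s$ realizes $\sim$ for a suitable marking
of $Y^s$. The inverse transform of a skyscraper has only been tensored with
$\cL(sa_i)$, so its Mukai vector is unchanged. The annihilator of that vector
is $\wedge^2w^\perp$. Hence the new cusp is $\pm w$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{main}]
Let $\bX$ and $\bY$ have period $\varphi$ and cusps $v,w$. By Proposition
\ref{samecusp} we may assume $v\ne\pm w$, and it suffices to find \emph{some}
equivalent pair with this period and with these cusps up to sign.

Suppose $(v,w)\ne0$, and let $M=\langle v,w\rangle^\perp$. The orbit of
$\varphi$ under the elements of $\Gamma$ fixing $v$ and $w$ has a rational
period in its closure. By Proposition \ref{rational} and Corollary \ref{open},
there is an equivalent pair with cusps $v,w$ and period $\gamma\varphi$, for
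some such element $\gamma$. Compose both markings with $\gamma^{-1}$.

Suppose $(v,w)=0$. Choose a cusp $u$ orthogonal to neither $v$ nor $w$. The
affine plane $\varphi+\C v+\C w\subset\cP_{v,w}$ contains a period orthogonal
to $u$. There the previous case, applied twice, gives an equivalent pair with
cusps $v,w$. By Corollary \ref{open} we may deform it to a very general period
$\psi$ of the plane. Denote the deformed manifolds again by $X,Y$ and the
kernel by $K$. Lemma \ref{vertical} gives fibrations $p$ and $q$ on them.

Each $K_y$ is indecomposable, so it is supported on a single fibre
$p^{-1}(h(y))$. The map $h\colon Y\to\PP^n$ has analytic graph, hence is
holomorphic. By Lemma \ref{vertical}(2) it factors as $h=h_1q$. So $p=h_1q$ on
the support of $K$, and symmetrically $q=h_2p$. The support maps onto both
factors, so $h_1$ and $h_2$ are mutually inverse. After identifying the bases,
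$K$ is supported on $X\times_{\PP^n}Y$.

Write $\varphi=\psi+sv+tw$. Lemma \ref{reglue} gives an equivalent pair with
period $\psi+sv$. A second application, with the two sides exchanged, gives one
with period $\varphi$.
\end{proof}

\section{The equivalences as mirror maps}

We collect three consequences which bear on the picture of \cite{BBHM}.

\smallskip
(a) Fibrewise T-duality needs no section, no projectivity and no assumption on
the singular fibres.

\begin{corol}\label{fibrewise}
Let $p\colon X\to\PP^n$ be a Lagrangian fibration on a manifold of $\Kn$ type.
Let $f$ be the primitive class on the ray of $p^*\cO(1)$, and let
$b\in H^{0,2}(X)$. There are a Lagrangian fibration $Y\to\PP^n$ of $\Kn$ type,
a class $b'$, and an equivalence $D(Y,b')\to D(X,b)$ whose kernel is supported
on the fibre product. Its isometry takes the point class $\beta_Y$ to $\pm f$
modulo $\beta_X$.
\end{corol}

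\begin{proof}
Put $v=\beta$ and $w=e^{\delta/2}(f+\beta)$. These are orthogonal cusps. Let
$X_t$ be the degenerate twistor deformation of $X$ with period $\sigma+tf$. By
Theorem \ref{main} and the end of its proof, for a very general $t$ and a very
general gerbe on $X_t$ there is a fibrewise equivalence with a marked manifold
of cusp $w$.

Apply Lemma \ref{reglue} to the gerbe of the latter, with parameter $s$. This
replaces $X_t$ by $X_{t+cs}$, for a constant $c$. We have $c\ne0$, because the
periods obtained are distinct modulo $v$, while one manifold has only countably
many markings. So we can reach the fibration $X$ itself. A second application
of the lemma reaches the gerbe $b$.

The cusps are still $\pm v$ and $\pm w$. Hence $\beta_Y$ corresponds, modulo
$\beta_X$, to a primitive isotropic $(1,1)$-class $f'$ on $X$. The transform of
a point is supported on a fibre, so $f\wedge\beta$ annihilates its Mukai
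vector. Therefore $(f,f')=0$, and $f'=\pm f$.
\end{proof}

(b) The mirror map is global. A transform with cusps $v\ne\pm w$ identifies two
families of twisted manifolds with the same period domain $\cP_{v,w}$. By
Theorem \ref{main}, corresponding members are equivalent at every point. For
the transform of \cite{BBHM}, the infinitesimal mirror map is the differential
of this identification along the deformations preserving the Picard lattice.
In the planes $\varphi+sv+tw$, the parameter $s$ is a B-field on $X$ and a
complex modulus of $Y$, and the reverse holds for $t$. This is the exchange
found by Donagi and Pantev \cite{DP} for surfaces.

\smallskip
(c) A bimeromorphic map between hyperk\"ahler manifolds acts on $H^2$ as a
parallel transport \cite[\S3]{Ma1}. So bimeromorphic K\"ahler manifolds of
$\Kn$ type, twisted by any corresponding gerbes, are Fourier--Mukai equivalent.
For projective manifolds and torsion gerbes this is the theorem of \cite{MSYZ}.

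\smallskip
\emph{Conclusions.} For manifolds of $\Kn$ type with arbitrary B-fields, the
Fourier--Mukai class is determined by the $\Gamma$-orbit of the period, and
conversely. Two questions are not settled here. Our kernels are complexes, and
we do not show that the one in Corollary \ref{fibrewise} can be chosen to be a
sheaf. We also do not treat the other deformation types, for which one would
first need a replacement for Proposition \ref{rational}.

\section{Appendix}

\begin{prop}\label{congruence}
Let $X$ be of $\Kn$ type, $n\ge2$. Let $f\in H^2(X,\Z)$ be primitive and
isotropic of divisibility $d$, and let $\ell$ be a prime dividing $d$. Then
$\int_Xf^n\ch G\in\ell\Z$ for every class $G$ in topological K-theory.
\end{prop}

\begin{proof}
By \cite[Lemma 2.5, Example 3.1]{Ma3}, $d^2$ divides $n-1$, and up to parallel
transport and sign we may take the following model. The manifold $X$ is the
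moduli space of stable sheaves with Mukai vector $(0,dh,\chi)$ on a K3 surface
$\Sigma$ with Picard group $\Z h$, and $f$ is the pullback of the hyperplane
class of $|dh|$. The integer $\chi$ is prime to $d$ and matters only modulo
$d$. We take it prime to $h^2$ as well, so that there is a universal sheaf
$\mathcal E$. The class $f^n$ is that of a smooth fibre $J$, the Jacobian of a
curve of genus $n$, with theta class $\Theta$.

For $x\in K_{\rm top}(\Sigma)$ let $e_x\in K_{\rm top}(X)$ be the direct image
of $x\otimes\mathcal E$. The Chern classes of the $e_x$ generate
$H^\bullet(X,\Z)$ \cite[Thm.~1]{Ma2}. This remains true after tensoring
$\mathcal E$ with a topological line bundle on $X$, because the classes
$c_1(e_x)$ with $\operatorname{rk}e_x=0$ already give all of $H^2(X,\Z)$. Now
$c_i(e)$ is the leading term of $\gamma^i(e-\operatorname{rk}e)$, and the
Atiyah--Hirzebruch spectral sequence degenerates. So the exterior powers of the
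$e_x$ generate the ring $K_{\rm top}(X)$.

If $x$ has rank $r$, then $e_x$ has rank $k=r\chi+d\,h\cdot c_1(x)$, and
Riemann--Roch gives $\ch(e_x|_J)=(k-r\Theta)e^c$, with $c$ independent of $x$.
Choose $x_0$, of rank $r_0$, for which $k=1$, and normalize $\mathcal E$ so
that $c_1(e_{x_0})=0$. Then $c=r_0\Theta$. Moreover $r_0$ is prime to $\ell$,
and $kr_0\equiv r\pmod\ell$ for every $x$.

Put $z=te^{r_0\Theta}$ and $u=z/(1+z)$. By Newton's formula, the generating
series of the Chern characters of the exterior powers of $e_x|_J$ is
\[
\lambda=(1+z)^k\exp(-r\Theta u).
\]
We regard its coefficients as formal series $P=\sum a_i\Theta^i/i!$ with
$a_i\in\Z$. With $\partial=d/d\Theta$ we have
$\int_JP=a_n=(\partial^nP)(0)$. From now on we compute modulo $\ell$ in this
ring of series, where $\Theta^\ell=0$ and $z^\ell=t^\ell$. Expanding $u$ in
powers of $z$ gives $\partial^\ell u=\partial u$ and
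$\partial^{\ell-1}u=u-u^\ell$. The logarithmic derivative of $\lambda$ is
\[
\omega=\partial\lambda/\lambda=-r\Theta\,\partial u .
\]
Jacobson's formula
$\partial^\ell\lambda/\lambda=\omega^\ell+\partial^{\ell-1}\omega$ then gives
\[
\partial^\ell\lambda=\bigl(ru-r\Theta\,\partial u-ru^\ell\bigr)\lambda
=r_0\,t\frac{d\lambda}{dt}-\frac{r\,t^\ell}{1+t^\ell}\,\lambda .
\]

Let $\mathcal R$ be the ring generated by the coefficients of all the series
$\lambda$. The last formula shows that $\mathcal R$ is stable under the
derivation $\partial^\ell$. Since $\omega$ vanishes at $\Theta=0$, we have
$(\partial P)(0)=0$ for all $P\in\mathcal R$. As $\ell$ divides $n-1$,
\[
(\partial^nP)(0)=\bigl(\partial\,(\partial^\ell)^{(n-1)/\ell}P\bigr)(0)=0
\qquad\text{for all }P\in\mathcal R.\qedhere
\]
\end{proof}

\end{document}
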